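\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\ra}{\rightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title{A Hurwitz bound for non-Galois coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The double coset algebra of a covering $X \ra C$ of complex curves acts on the Jacobian of $X$. We show that the dimension of its image is at most an absolute constant times the genus of $X$. This is the non-Galois version of Hurwitz's theorem asked for by Ellenberg. It follows from a bound for the multiplicities in the permutation character of the monodromy group. We also bound the rank of the monodromy group of an indecomposable covering linearly in the genus, unless the Galois closure has genus at most one.
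\end{abstract}

\maketitle

\section{Introduction}

A \textit{covering} is a nonconstant morphism $X \ra C$ of smooth irreducible projective complex curves. Let $Y \ra C$ be its Galois closure, $G$ the Galois group, and $H$ the subgroup with $X = Y/H$. The double cosets of $H$ in $G$ correspond to the irreducible components of $X \times_C X$. These are correspondences on $X$, and so they define a homomorphism
$$
\QQ[H \backslash G/H] \ra \End_{\QQ}(JX).
$$
Its image $\cH_{X/C}$ is called the \textit{Hecke algebra} of the covering. In this paper we bound its dimension in terms of the genus $g$ of $X$.\\

If the covering is Galois and $g \geq 2$, then $\cH_{X/C}$ is a quotient of $\QQ[G]$, and Hurwitz's theorem gives $\dim \cH_{X/C} \leq 84(g-1)$. For a non-Galois covering neither the degree nor the number of double cosets is bounded in terms of $g$, and the evident estimate is only $\dim \cH_{X/C} \leq \dim \End_{\QQ}(JX) \leq 2g^2$. Ellenberg constructed Jacobians with real multiplication from these algebras in \cite{e}. At the end of that paper he asked about a ``non-Galois version of Hurwitz's theorem'', that is, about a linear bound valid for all coverings. Our first result is that there is one.\\

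\noindent {\bf Theorem 1.} {\it For every covering $X \ra C$ with $X$ of genus $g$,
$$
\dim_{\QQ} \cH_{X/C} \leq 3 \cdot 10^8 \, g.
$$}

The order of growth cannot be lowered, since the cyclic covering $(x,y) \mapsto y$ of the line by the curve $y^2 = x^{2g+1}+1$ has a Hecke algebra of dimension $2g$. We have not tried to optimize any constants. One consequence is that Hecke algebras can produce an isogeny factor $A^k$ of $JX$ only for $k = O(\sqrt g)$; see Corollary \ref{cor:powers}.

Theorem 1 is deduced from an inequality for a single representation. Recall that $\dim V^H$ is the multiplicity of the irreducible representation $V$ in the permutation representation of $G$ on $G/H$.\\

\noindent {\bf Theorem 2.} {\it Let $X \ra C$ be a covering of degree $n$ with $X$ of genus $g$, and let $V$ be a complex irreducible representation of $G$.
\begin{enumerate}
\item If $\dim V^H \geq 10^8$, then
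$$
n \cdot \frac{\dim V^H}{\dim V} \leq 10^8 \, g.
$$
\item In all cases $\dim V^H \leq \max(10^8,\, 10^4 \sqrt g)$. In particular, the multiplicities in the permutation characters of the monodromy groups of rational functions are bounded by an absolute constant.
\end{enumerate}}

\vspace{0.3cm}

For $H = \{1\}$ the inequality in (1) reads $|G| \leq 10^8 g$, which is Hurwitz's bound up to the constant.

A covering of degree $n>1$ is \textit{indecomposable} if $H$ is a maximal subgroup of $G$. For such coverings we can bound the double coset algebra itself.\\

\noindent {\bf Theorem 3.} {\it Let $X \ra C$ be an indecomposable covering with $X$ of genus $g$. If its Galois closure has genus at least $2$, then $X \times_C X$ has at most $10^8(g+1)$ irreducible components.}

\vspace{0.5cm}

The maps $x \mapsto x^p$, with $p$ prime, show that the assumption on the Galois closure is needed. They also show that Theorem 2 (1) requires some lower bound on $\dim V^H$. All three theorems hold for tame coverings in positive characteristic, whereas Theorem 1 fails for wild ones.

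Monodromy groups of indecomposable coverings of small genus have been studied intensively since the paper \cite{gt} of Guralnick and Thompson. For fixed $g$ and sufficiently large degree they were determined by Neftin and Zieve \cite{nz}. Their list relies on the classification of finite simple groups, and it implies Theorem 3 with an unspecified function of $g$ in place of $10^8(g+1)$. Theorems 1 and 2 concern arbitrary transitive groups, and none of our proofs uses the classification.

Hurwitz's argument rests on the fact that all ramification indices in a fibre of a Galois covering are equal. Neftin and Zieve \cite{nz}, following an idea of Do and Zieve, use Castelnuovo's inequality to show that in certain coverings almost all of them are equal. We need a statement of this kind in Section 3.2. For genus estimates of Hurwitz type for components of fibre products see also Pakovich \cite{p}. The main new step is the following. If a suitable element of an inertia group moves $\mu$ sheets, then a multiplicity $m$ forces the sheets of a minimal counterexample to be connected by correspondences of degree $O(\mu/m)$. This produces an element which moves only $O(g+\mu/m)$ sheets, and for large $m$ we conclude by choosing $\mu$ minimal.

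Section 2 recalls the facts on representations that we need. In Section 3 we study the fixed points of the inertia groups: 3.1 contains a positivity inequality, from which we derive an approximate form of Hurwitz's argument in 3.2 and an estimate for irreducible representations in 3.3. Theorem 2 is proved in 4.1 and Theorem 1 in 4.2. Section 5 gives the proof of Theorem 3 and ends with remarks on positive characteristic.

\section{Preliminaries}

\subsection{Notation}

From now on $Y \ra C$ is any Galois covering with group $G$, and $H$ is any subgroup of $G$. We put
$$
X = Y/H, \qquad \Omega = G/H, \qquad n = |\Omega|, \qquad g = g(X), \qquad g_0 = g(C).
$$
Except in Section 5, the action of $G$ on $\Omega$ need not be faithful. For $\tau \in G$ we denote by $\Fix(\tau)$ the set of points of $\Omega$ fixed by $\tau$, and by $M(\tau)$ its complement. The average over a finite set is written $\av$.

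Over each branch point of $Y \ra C$ choose a generator of an inertia group, and call these elements $\sigma_1, \ldots, \sigma_b$. By a \textit{small power} we mean an element $\sigma_i^k$ with $1 \leq k \leq 6$. If $o_i$ is the number of cycles of $\sigma_i$ on $\Omega$, the Riemann--Hurwitz formula is
\begin{equation} \label{eq:RH}
2g-2 = (2g_0-2)n + \sum_{i=1}^b (n - o_i).
\end{equation}
In particular,
\begin{equation} \label{eq:base}
n \geq g \quad \text{implies} \quad g_0 \leq 1.
\end{equation}

An \textit{orbital} is an orbit $\Gamma$ of $G$ on $\Omega \times \Omega$. The orbitals correspond to the double cosets of $H$. The cardinality $d_\Gamma$ of $\Gamma(x) = \{y \;|\; (x,y) \in \Gamma\}$ does not depend on $x$ and is called the \textit{valency} of $\Gamma$. Thus $|\Gamma| = n d_\Gamma$, and every point is also the second coordinate of exactly $d_\Gamma$ pairs in $\Gamma$. For a real number $t>0$ let $E_t$ be the equivalence relation on $\Omega$ generated by the orbitals of valency at most $t$. It is $G$-invariant. We call $\Omega$ \textit{$t$-connected} if $E_t$ has only one class.

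An \textit{invariant matrix} is a function $a: \Omega \times \Omega \ra \CC$ which is constant on orbitals. It acts on $\CC^\Omega$ by $(af)(x) = \sum_y a(x,y) f(y)$, and this action commutes with $G$. We write $\deg a = \sum_y a(x,y)$.

Hermitian products are linear in the first variable. The product on $\CC^\Omega$ is $\sum_x f(x) \overline{f'(x)}$. Matrices and linear operators always carry the Hilbert--Schmidt norm $\|\xi\|^2 = \Tr(\xi \xi^*)$.

\subsection{The homology of $Y$}

The letter $V$ denotes a complex irreducible unitary representation of $G$, and sums over $V$ run over isomorphism classes. Put
$$
D_V = \dim V, \qquad m_V = \dim V^H, \qquad R_V = \frac{n \, m_V}{D_V}.
$$
By Frobenius reciprocity,
\begin{equation} \label{eq:frob}
\sum_V m_V D_V = n \quad \text{and} \quad \sum_V m_V^2 = |H \backslash G/H|.
\end{equation}
The multiplicity of $V$ in $H_1(Y,\CC)$ is given by the classical formula (see \cite{b} or \cite{e})
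\begin{equation} \label{eq:CW}
h_V = 2 \dim V^G + (2g_0-2) D_V + \sum_{i=1}^b \left( D_V - \dim V^{\sigma_i} \right).
\end{equation}

\begin{lem} \label{lem:hecke}
We have
$$
2g = \sum_V h_V m_V \quad \text{and} \quad \dim_{\QQ} \cH_{X/C} = \sum_{h_V > 0} m_V^2.
$$
\end{lem}

\begin{proof}
The complexification of $\QQ[H \backslash G/H]$ is $\bigoplus_V \End(V^H)$. It acts in the natural way on $H_1(X,\CC) \simeq H_1(Y,\CC)^H \simeq \bigoplus_V (V^H)^{h_V}$. Both formulas follow, because $\End_{\QQ}(JX)$ acts faithfully on $H_1(X,\QQ)$.
\end{proof}

\begin{lem} \label{lem:six}
If $D_V > 6$, then $Y/\ker V$ has genus at least $2$.
\end{lem}

\begin{proof}
The group $G/\ker V$ acts faithfully on $Y/\ker V$. A finite group of automorphisms of $\PP^1$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. A finite group of automorphisms of a curve of genus $1$ has an abelian subgroup of index at most $6$. None of these groups has an irreducible representation of degree greater than $6$.
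\end{proof}

\subsection{Representations of the double coset algebra}

Suppose $m_V > 0$. For $x = \gamma H \in \Omega$ let $\iota_x: V^H \ra V$ be the map $v \mapsto \gamma v$. It is an isometry onto the space of vectors fixed by the stabilizer $G_x$, and $\iota_{\gamma x} = \gamma \iota_x$ for all $\gamma \in G$. By Schur's lemma and a comparison of traces,
\begin{equation} \label{eq:tight}
\sum_{x \in \Omega} \iota_x \iota_x^* = R_V \cdot 1_V.
\end{equation}
For $u \in V$ and $v \in V^H$ define $f_{u,v} \in \CC^\Omega$ by $f_{u,v}(x) = \langle \iota_x v, u \rangle$. Schur's orthogonality relations say that
\begin{equation} \label{eq:schur}
\langle f_{u,v}, f_{u',v'} \rangle = \frac{n}{D_V} \langle v,v' \rangle \langle u',u \rangle,
\end{equation}
and that such functions are orthogonal if they come from non-isomorphic representations.

The operator
$$
\Phi_V(x,y) = \iota_x^* \iota_y \in \End(V^H)
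$$
depends only on the orbital $\Gamma$ containing $(x,y)$. We also denote it by $\Phi_V(\Gamma)$ and put
$$
\eps_{V,\Gamma} = \sqrt{d_\Gamma D_V/n} \;\, \Phi_V(\Gamma).
$$

\begin{lem} \label{lem:frame}
For all $\xi \in \End(V^H)$ and $x \in \Omega$,
$$
\sum_\Gamma |\langle \xi, \eps_{V,\Gamma} \rangle|^2 = \frac{D_V}{n} \sum_{y \in \Omega} |\langle \xi, \Phi_V(x,y) \rangle|^2 = \|\xi\|^2.
$$
Moreover $\|\eps_{V,\Gamma}\| \leq 1$ for every $\Gamma$, and $\sum_\Gamma \|\eps_{V,\Gamma}\|^2 = m_V^2$.
\end{lem}

\begin{proof}
Let $(v_j)$ be an orthonormal basis of $V^H$. As functions of $y$, the entries $\langle \Phi_V(x,y) v_j, v_k \rangle$ are the $f_{\iota_x v_k, v_j}$. By \eqref{eq:schur} they are pairwise orthogonal of squared norm $n/D_V$, which gives the displayed identity. For the last two assertions take $\xi = \eps_{V,\Gamma}$, respectively sum over an orthonormal basis of $\End(V^H)$.
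\end{proof}

Let $a$ be an invariant matrix. The operator
$$
a_V = \sum_y a(x,y) \Phi_V(x,y) \in \End(V^H)
$$
is independent of $x$. The image of $\sum_y a(x,y) \iota_y$ is fixed by $G_x$, so this map equals $\iota_x a_V$. Hence
\begin{equation} \label{eq:action}
a f_{u,v} = f_{u,\, a_V v}.
\end{equation}
In other words, $\CC^\Omega \simeq \bigoplus_V \overline{V} \otimes V^H$, and $a$ acts as $\bigoplus_V 1 \otimes a_V$.

For $\tau \in G$ put
$$
r_V(\tau) = D_V - \dim V^\tau.
$$
If $r_V(\tau) > 0$, then $a_V$ can be read off from the points moved by $\tau$. The next lemma makes this quantitative.

\begin{lem} \label{lem:local}
Let $\tau \in G$ and $M = M(\tau)$.

\noindent {\em (1)} If $m_V > 0$ and $r_V(\tau) > 0$, then $R_V \leq |M|$.

\noindent {\em (2)} Every invariant matrix $a$ satisfies
$$
\sum_{m_V > 0} r_V(\tau) \, \|a_V\|^2 \leq \sum_{x,y \in M} |a(x,y)|^2.
$$
\end{lem}

\begin{proof}
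Let $u \in V$ be orthogonal to $V^\tau$. If $x \notin M$, then the image of $\iota_x$ lies in $V^\tau$, and so $\iota_x^* u = 0$. If $u$ is a unit vector, \eqref{eq:tight} therefore gives $R_V = \sum_{x \in M} \|\iota_x^* u\|^2 \leq |M|$. This is (1).

Now let $V$ vary, let $u$ run through an orthonormal basis of $(V^\tau)^\perp$, and let $v$ run through one of $V^H$. The functions $\sqrt{D_V/n} \, f_{u,v}$ are orthonormal and supported on $M$. By \eqref{eq:action} their images under $a$ are supported on $M$ as well, and have norm $\|a_V v\|$. The sum of the squares of these norms is the left hand side of (2). It is at most the squared norm of the submatrix $(a(x,y))_{x,y \in M}$.
\end{proof}

\section{Fixed points of the inertia groups}

\subsection{A positivity inequality}

The following proposition expresses the fact that the numbers $h_V$ are nonnegative. For $g_0 = 0$ this fact is a case of Scott's inequality \cite{sc}. The proposition plays for us the role that Castelnuovo's inequality plays in \cite{nz}.

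\begin{prop} \label{prop:pos}
Let $a$ be a positive semidefinite invariant matrix with nonnegative real entries and $a(x,x) = 1$. Then for every $i$,
$$
\av_{\gamma \in \langle \sigma_i \rangle} \; \sum_{x \in M(\gamma)} a(x, \gamma x) \leq 2g + 2\deg a.
$$
\end{prop}

\begin{proof}
Denote the left hand side by $\lambda_i$, and let $\Pi_i$ be the operator $\av_{\gamma \in \langle \sigma_i \rangle} \gamma$ on $\CC^\Omega$. The average number of fixed points of an element of $\langle \sigma_i \rangle$ is $o_i$. With $V$ running over the representations with $m_V>0$, we thus have
\begin{align*}
\sum_V \dim V^G \cdot \Tr a_V &= \deg a, \\
\sum_V D_V \cdot \Tr a_V &= \Tr a = n, \\
\sum_V \dim V^{\sigma_i} \cdot \Tr a_V &= \Tr(a \Pi_i) = o_i + \lambda_i.
\end{align*}
Each $a_V$ is positive semidefinite. So \eqref{eq:CW} and \eqref{eq:RH} give
$$
0 \leq \sum_V h_V \Tr a_V = 2 \deg a + 2g - 2 - \sum_{i=1}^b \lambda_i.
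$$
Since all $\lambda_i$ are nonnegative, the proposition follows.
\end{proof}

\subsection{Hurwitz's argument for $t$-connected coverings}

We first show that a small power fixes either few points or almost all of them. The averaging over a ball in the proof is of the kind used for isoperimetric inequalities on groups, as in \cite{cs}.

\begin{lem} \label{lem:iso}
If $\Omega$ is $t$-connected, then every small power $\tau$ satisfies
$$
\min \left( |\Fix(\tau)|, \, |M(\tau)| \right) \leq 2 \cdot 10^4 (g+t).
$$
\end{lem}

\begin{proof}
Write $\tau = \sigma_i^k$. Let $F$ be the smaller of the two sets and $u = |F|$. With $\gamma$ uniformly distributed in $G$, define
$$
\rho(x,y) = \frac{n}{2} \Prob(\text{exactly one of } \gamma x, \gamma y \text{ lies in } F).
$$
This function is symmetric, is constant on orbitals, vanishes on the diagonal and satisfies the triangle inequality. For $(x,y) \in \Gamma$ the pair $(\gamma x, \gamma y)$ is uniformly distributed in $\Gamma$, and each of its coordinates is uniformly distributed in $\Omega$. Hence
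$$
\rho(\Gamma) = \frac{1}{d_\Gamma} \left| \Gamma \cap \big( M(\tau) \times \Fix(\tau) \big) \right|.
$$

We claim that
\begin{equation} \label{eq:rho}
\rho(\Gamma) \leq 24 (g + d_\Gamma) \quad \text{for every orbital } \Gamma.
\end{equation}
Put $a(x,y) = |\Gamma(x) \cap \Gamma(y)|/d_\Gamma$. This is a Gram matrix which satisfies the assumptions of Proposition \ref{prop:pos}, and $\deg a = d_\Gamma$. Let $(x,z) \in \Gamma$ with $x \in M(\tau)$ and $z \in \Fix(\tau)$. All elements of $\langle \tau \rangle$ fix $z$, at least half of them move $x$, and $\langle \tau \rangle$ has index at most $6$ in $\langle \sigma_i \rangle$. So at least one twelfth of all $\gamma \in \langle \sigma_i \rangle$ fix $z$ and move $x$. For these $\gamma$ we have $z \in \Gamma(x) \cap \Gamma(\gamma x)$. Summing over the pairs $(x,z)$, we obtain $\rho(\Gamma)/12 \leq 2g + 2d_\Gamma$ from Proposition \ref{prop:pos}. This proves \eqref{eq:rho}.

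Fix $x \in \Omega$. We have $\rho(x,y) = u - \kappa(y)$, where
$$
\kappa(y) = n \Prob(\gamma x \in F \text{ and } \gamma y \in F) \geq 0, \qquad \sum_y \kappa(y) = u^2.
$$
Put $s = 24(g+t)$ and suppose that $u \geq 800 s$. Then $u>0$, and it follows that
\begin{equation} \label{eq:ball}
\left| \{ y \;|\; \rho(x,y) \leq u/2 \} \right| \leq 2u.
\end{equation}
The average of $\rho(x,y)$ over $y$ is $u - u^2/n \geq u/2$, so there is a point $y$ with $\rho(x,y) \geq u/2$. Join $x$ to $y$ by a chain whose steps lie in orbitals of valency at most $t$. By \eqref{eq:rho} the function $\rho(x,\cdot)$ changes by at most $s$ in each step. It therefore takes a value in each of the $200$ disjoint intervals
$$
\left[ \frac{u}{4} + js, \; \frac{u}{4} + (j+1)s \right) \subset \left[ \frac{u}{4}, \frac{u}{2} \right), \qquad j = 0, \ldots, 199.
$$
This gives $200$ different orbitals $\Gamma$ with $u/4 \leq \rho(\Gamma) < u/2$. By \eqref{eq:rho} each of them has valency
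$$
d_\Gamma \geq \frac{u}{96} - g \geq \frac{u}{96} - \frac{u}{19200} > \frac{u}{100},
$$
contradicting \eqref{eq:ball}. Hence $u < 800 s = 19200(g+t)$.
\end{proof}

Suppose that $g_0 \leq 1$ and that $K$ is a normal subgroup of $G$ with $g(Y/K) \geq 2$. Then $Y/K \ra C$ is ramified, so some $\sigma_i$ lies outside $K$. We may therefore define
$$
\mu(K) = \min \{ \, |M(\tau)| \;:\; \tau \text{ a small power}, \; \tau \notin K \}.
$$

\begin{prop} \label{prop:hurwitz}
Under these assumptions, if $\Omega$ is $t$-connected, then
$$
\mu(K) \leq 2 \cdot 10^7 (g+t).
$$
\end{prop}

\begin{proof}
Let $e_i$ be the order of $\sigma_i$ in $G/K$, and put $e_i' = \min(e_i,7)$. Since $g(Y/K) \geq 2$, we have $2g_0 - 2 + \sum_i (1 - 1/e_i) > 0$. There is then a set $I$ of at most five indices with
\begin{equation} \label{eq:42}
2g_0 - 2 + \sum_{i \in I} \left( 1 - \frac{1}{e_i'} \right) \geq \frac{1}{42}.
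\end{equation}
Indeed, if $g_0 = 1$, one index with $e_i \geq 2$ suffices. If $g_0 = 0$, there are at least three indices with $e_i \geq 2$. If there are five or more, any five will do. If there are exactly four, then one of the $e_i$ is at least $3$, and the left hand side is at least $1/6$. If there are exactly three, then $\sum 1/e_i < 1$ for these indices. This remains true for the $e_i'$, since at most one of the three equals $2$ and $\frac12 + \frac13 + \frac17 < 1$. As in Hurwitz's theorem, it follows that $\sum 1/e_i' \leq 41/42$.

Put $u_0 = 2 \cdot 10^4 (g+t)$. We may assume that $\mu(K) > u_0$. For $1 \leq k < e_i'$ the element $\sigma_i^k$ is a small power outside $K$, so by Lemma \ref{lem:iso} it fixes at most $u_0$ points. Thus $\sigma_i$ has at most $u_0/k$ cycles of length $k$, and
$$
o_i \leq \frac{n}{e_i'} + \left( 1 + \frac12 + \cdots + \frac16 \right) u_0 \leq \frac{n}{e_i'} + \frac52 \, u_0.
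$$
Now \eqref{eq:RH} and \eqref{eq:42} give $2g \geq \frac{n}{42} - \frac{25}{2} u_0$. Hence
$$
\mu(K) \leq n \leq 84 g + 525 u_0 \leq 2 \cdot 10^7 (g+t). \qedhere
$$
\end{proof}

\subsection{Small powers in irreducible representations}

If $\tau$ moves $\mu$ points, its fixed space in $\CC^\Omega$ has relative codimension at least $\mu/2n$. For a small power a comparable estimate holds already on a few irreducible constituents.

\begin{prop} \label{prop:rank}
Let $\tau$ be a small power and $\mu = |M(\tau)|$. Let $\cV$ be a nonempty set of pairwise non-isomorphic irreducible representations $V$ with $m_V > 0$ and $r_V(\tau) > 0$, and put $N = \sum_{V \in \cV} m_V^2$. Then

\noindent {\em (1)} $\mu \geq N$.

\noindent {\em (2)} If $N \geq 10^3$ and $\mu \geq 10^3 g$, then
$$
\sum_{V \in \cV} m_V^2 \, \frac{n \, r_V(\tau)}{D_V} \geq \frac{N \mu}{3}.
$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:local} (1) we have $R_V \leq \mu$ for all $V \in \cV$. So \eqref{eq:frob} gives
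$$
N = \sum_{V \in \cV} R_V \, \frac{m_V D_V}{n} \leq \mu,
$$
which is (1). For (2) consider the invariant matrix
$$
\theta(x,y) = \frac{1}{N} \sum_{V \in \cV} m_V \Tr \Phi_V(x,y).
$$
It is a positive combination of Gram matrices, and $\theta(x,x) = 1$. By Schur's product theorem the matrix $a(x,y) = |\theta(x,y)|^2$ is positive semidefinite too. The functions $\Tr \Phi_V(x,\cdot)$ are pairwise orthogonal. By Lemma \ref{lem:frame} with $\xi = 1$, their squared norms are the $R_V$. Hence
$$
\deg a = \frac{1}{N^2} \sum_{V \in \cV} m_V^2 R_V \leq \frac{\mu}{N}.
$$
The group $\langle \tau \rangle$ has index at most $6$ in one of the $\langle \sigma_i \rangle$. So Proposition \ref{prop:pos} yields
$$
\av_{\gamma \in \langle \tau \rangle} \; \sum_{x \in M(\gamma)} |\theta(x,\gamma x)|^2 \leq 12 \left( g + \frac{\mu}{N} \right) \leq \frac{\mu}{36}.
$$
Every $\gamma \in \langle \tau \rangle$ moves at most $\mu$ points. By the Cauchy--Schwarz inequality,
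$$
\av_{\gamma \in \langle \tau \rangle} \; \sum_{x \in M(\gamma)} |\theta(x,\gamma x)| \leq \frac{\mu}{6}.
$$
The average of $|\Fix(\gamma)|$ is the number of cycles of $\tau$, which is at most $n - \mu/2$. Together we get
\begin{equation} \label{eq:theta}
\Big| \av_{\gamma \in \langle \tau \rangle} \; \sum_{x \in \Omega} \theta(x,\gamma x) \Big| \leq n - \frac{\mu}{3}.
\end{equation}

On the other hand, \eqref{eq:tight} shows that
$$
\sum_x \Tr \Phi_V(x,\gamma x) = \sum_x \Tr(\iota_x^* \gamma \iota_x) = R_V \Tr(\gamma \,|\, V).
$$
The average of this over $\langle \tau \rangle$ is $R_V (D_V - r_V(\tau))$. Therefore the average in \eqref{eq:theta} equals
$$
\frac{1}{N} \sum_{V \in \cV} m_V R_V \big( D_V - r_V(\tau) \big) = n - \frac{1}{N} \sum_{V \in \cV} m_V^2 \, \frac{n \, r_V(\tau)}{D_V},
$$
and (2) follows.
\end{proof}

\section{Coverings with large multiplicities}

In the rest of the paper $c = 10^8$.

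\subsection{The bound for a single representation}

\begin{prop} \label{prop:main}
If $m_V \geq c$, then $R_V \leq cg$.
\end{prop}

\begin{proof}
Suppose there is a counterexample $(Y,G,H,V)$. Choose one with $n$ minimal. Keeping $Y$, $G$ and $H$, choose $V$ with $R_V$ maximal among the representations with $m_V \geq c$. We drop the index $V$ from $D$, $m$, $R$, $\Phi$ and $\eps$.

Since $n \geq R > cg$, we have $g_0 \leq 1$ by \eqref{eq:base}. Since $D \geq m > 6$, Lemma \ref{lem:six} shows that $\mu = \mu(\ker V)$ is defined. Let $\tau \notin \ker V$ be a small power with $|M(\tau)| = \mu$, and write $M = M(\tau)$ and $r = r_V(\tau)$. By Lemma \ref{lem:local} (1),
\begin{equation} \label{eq:mu}
\mu \geq R > cg.
\end{equation}
So Proposition \ref{prop:rank} applies to $\cV = \{V\}$ and gives
\begin{equation} \label{eq:r}
\frac{nr}{D} \geq \frac{\mu}{3}.
\end{equation}

Put $t = 3\mu/m$. It suffices to show that $\Omega$ is $t$-connected. For then Proposition \ref{prop:hurwitz} and \eqref{eq:mu} give the contradiction
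$$
\mu \leq 2 \cdot 10^7 \left( \frac{\mu}{c} + \frac{3\mu}{c} \right) = \frac45 \, \mu.
$$
Let $x_0 \in \Omega$ be the coset $H$, let $\Omega'$ be its class for the relation $E = E_t$, and let $G'$ be the stabilizer of $\Omega'$. Then $\Omega' = G'/H$. Put $n' = |\Omega'|$. We show in three steps that $n' = n$.

\medskip
\noindent \textit{Step 1: The orbitals outside $E$ contribute little.} Define an operator $S$ on the space $\End(V^H)$ by
$$
S\xi = \sum_{\Gamma \not\subset E} \langle \xi, \eps_\Gamma \rangle \, \eps_\Gamma.
$$
By Lemma \ref{lem:frame}, the same sum over the orbitals $\Gamma \subset E$ equals $\xi - S\xi$. We claim that
\begin{equation} \label{eq:S}
\|S\|^2 \leq m.
\end{equation}
For $\xi \in \End(V^H)$ let $a^\xi$ be the invariant matrix with
$$
a^\xi(x,y) = \frac{D}{n} \langle \xi, \Phi(x,y) \rangle \quad \text{for } (x,y) \notin E,
$$
and $a^\xi(x,y) = 0$ for $(x,y) \in E$. Then $(a^\xi)_V = S\xi$. Apply Lemma \ref{lem:local} (2) to $a^\xi$ and let $\xi$ run through an orthonormal basis. Adding the inequalities, we get
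$$
r \, \|S\|^2 \leq \frac{D^2}{n^2} \sum_{\substack{x,y \in M \\ (x,y) \notin E}} \|\Phi(x,y)\|^2.
$$
An orbital $\Gamma \not\subset E$ has valency greater than $t$. Since $\|\eps_\Gamma\| \leq 1$, it satisfies $\|\Phi(\Gamma)\|^2 \leq n/(Dt)$. Using \eqref{eq:r} we conclude that
$$
\|S\|^2 \leq \frac{D \mu^2}{n r t} \leq \frac{3\mu}{t} = m.
$$

\medskip
\noindent \textit{Step 2: The representation $W \subset V$ of $G'$ generated by $V^H$ is irreducible.} Suppose that $W = W_1 \oplus W_2$ is an orthogonal sum of nonzero subrepresentations. Then $V^H = W_1^H \oplus W_2^H$, and both summands are nonzero, because $V^H$ generates $W$. Every orbital $\Gamma \subset E$ contains a pair $(x_0, \gamma x_0)$ with $\gamma \in G'$, and
$$
\langle \Phi(x_0, \gamma x_0) v, v' \rangle = \langle \gamma v, v' \rangle \quad \text{for } v, v' \in V^H.
$$
Hence $\eps_\Gamma$ is block diagonal for this decomposition of $V^H$. It follows that $S\xi = \xi$ whenever the two diagonal blocks of $\xi$ vanish. Such $\xi$ form a space of dimension at least $2(m-1)$. So $\|S\|^2 \geq 2(m-1) > m$, contradicting \eqref{eq:S}.

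\medskip
\noindent \textit{Step 3: $V$ is induced from $W$.} Put $D' = \dim W$. We have $W^H = V^H$, and $\Phi_W$ is the restriction of $\Phi$ to $\Omega' \times \Omega'$. By Step 2 we may apply Lemma \ref{lem:frame} to $G'$, $H$ and $W$. This gives
$$
\langle \xi - S\xi, \xi \rangle = \frac{D}{n} \sum_{y \in \Omega'} |\langle \xi, \Phi(x_0,y) \rangle|^2 = \beta \, \|\xi\|^2, \quad \text{where } \beta = \frac{D n'}{n D'}.
$$
Thus $S$ is the scalar $1 - \beta$ on a space of dimension $m^2$. By \eqref{eq:S} we have $m^2 (1-\beta)^2 \leq m$, and in particular $\beta > 1/2$. Therefore
$$
\dim \Ind_{G'}^G W = \frac{n D'}{n'} = \frac{D}{\beta} < 2D.
$$
By Frobenius reciprocity $\Ind_{G'}^G W$ contains $V$. If it were larger than $V$, it would have an irreducible constituent $V_1$ of degree less than $D$. The restriction of $V_1$ to $G'$ would contain $W$, so that $m_{V_1} \geq m$ and $R_{V_1} > R$. This contradicts the choice of $V$. Hence $\Ind_{G'}^G W \simeq V$ and $\beta = 1$.

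Now consider the covering $X \ra Y/G'$, of degree $n'$. We have $\dim W^H = m \geq c$ and $n'm/D' = R > cg$. So $(Y,G',H,W)$ is a counterexample as well, and the minimality of $n$ gives $n' = n$.
\end{proof}

This proves part (1) of Theorem 2. By \eqref{eq:frob} we have $m_V D_V \leq n$, that is, $m_V^2 \leq R_V$. So $m_V \geq c$ implies $m_V^2 \leq cg$, which gives part (2).

\subsection{The dimension of the Hecke algebra}

We can now prove Theorem 1.

\begin{prop} \label{prop:dim}
The Hecke algebra satisfies $\dim_{\QQ} \cH_{X/C} \leq 3cg$.
\end{prop}

\begin{proof}
Split the sum for $\dim \cH_{X/C}$ in Lemma \ref{lem:hecke} according to the size of $m_V$. The terms with $m_V < c$ contribute at most
$$
c \sum_{h_V > 0} m_V \leq c \sum_V h_V m_V = 2cg.
$$
By Proposition \ref{prop:main} and \eqref{eq:frob}, the remaining terms contribute at most
$$
\sum_{m_V \geq c} R_V \, \frac{m_V D_V}{n} \leq cg. \qedhere
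$$
\end{proof}

A subalgebra of $\End_{\QQ}(JX)$ isomorphic to the matrix algebra $M_k(\QQ)$, not necessarily with the same unit, gives an isogeny factor $A^k$ of $JX$. For $k = g$ it gives an isogeny between $JX$ and a power of an elliptic curve. This is the extreme case of the completely decomposable Jacobians of Ekedahl and Serre \cite{es}. Since $\dim M_k(\QQ) = k^2$, we obtain the following limit on such constructions.

\begin{cor} \label{cor:powers}
If $\cH_{X/C}$ contains a subalgebra isomorphic to $M_k(\QQ)$, then $k \leq 2 \cdot 10^4 \sqrt g$. The case $k = g$ can occur only for $g \leq 3 \cdot 10^8$.
\end{cor}

\section{Indecomposable coverings}

If $H$ is maximal in $G$, then every orbital other than the diagonal connects $\Omega$. So it is enough to find one such orbital of small valency, and for this we can use all constituents of $\CC^\Omega$ together. The following proposition is Theorem 3 of the Introduction.

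\begin{prop} \label{prop:prim}
Suppose that $H$ is maximal in $G$, that $G$ acts faithfully on $\Omega$, and that $g(Y) \geq 2$. Then $|H \backslash G/H| \leq c(g+1)$.
\end{prop}

\begin{proof}
Assume the contrary, and let $\cV$ be the set of nontrivial $V$ with $m_V > 0$. By \eqref{eq:frob},
$$
N = \sum_{V \in \cV} m_V^2 = |H \backslash G/H| - 1 \geq c(g+1).
$$
In particular $n > g$, so that $g_0 \leq 1$ and $\mu = \mu(\{1\})$ is defined. Let $\tau \neq 1$ be a small power for which $M = M(\tau)$ has $\mu$ elements.

Every $V \in \cV$ is faithful. Indeed, a nontrivial normal subgroup $K$ is not contained in $H$, so $HK = G$. If $K$ acted trivially on $V$, then $V^H$ would be fixed by $G$. Hence $r_V(\tau) > 0$ for all $V \in \cV$. Proposition \ref{prop:rank} (1) gives $\mu \geq N > cg$, and so part (2) of that proposition applies.

Let $a$ be the characteristic function of an orbital $\Gamma$. Then $a_V = d_\Gamma \Phi_V(\Gamma)$, and Lemma \ref{lem:local} (2) gives
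$$
\frac{|\Gamma \cap (M \times M)|}{d_\Gamma} \geq \sum_{V \in \cV} \frac{n \, r_V(\tau)}{D_V} \, \|\eps_{V,\Gamma}\|^2.
$$
We sum over all $\Gamma$. Let $t$ be the smallest valency of an orbital other than the diagonal. On the left the diagonal contributes $\mu$, and the other orbitals together contribute at most $\mu^2/t$. On the right we use Lemma \ref{lem:frame} and Proposition \ref{prop:rank} (2). The result is
$$
\mu + \frac{\mu^2}{t} \geq \sum_{V \in \cV} m_V^2 \, \frac{n \, r_V(\tau)}{D_V} \geq \frac{N\mu}{3}.
$$
Hence $t \leq 3\mu/(N-3) < 4\mu/c$.

The relation $E_t$ is $G$-invariant and is larger than the diagonal. Since $H$ is maximal, $\Omega$ is $t$-connected. Now Proposition \ref{prop:hurwitz} gives
$$
\mu \leq 2 \cdot 10^7 (g+t) < 2 \cdot 10^7 \cdot \frac{5\mu}{c} = \mu,
$$
a contradiction.
\end{proof}

\begin{rem}
Theorems 1, 2 and 3 hold with the same constants for a separable, tamely ramified covering over an algebraically closed field of characteristic $p$. Its Galois closure $Y \ra C$ is tame as well. By Grothendieck's description of the tame fundamental group \cite[Exp.~XIII, Cor.~2.12]{sga} and Riemann's existence theorem, there is a complex Galois covering with the same group $G$, the same base genus and the same inertia groups. By \eqref{eq:RH} the corresponding quotient curves have the same genera. This gives Theorems 2 and 3. For Theorem 1 it remains to note that Lemma \ref{lem:hecke} is still valid. Indeed, in the tame case \eqref{eq:CW} gives the multiplicities in the $\ell$-adic Tate module of $JY$ for $\ell \neq p$ (see \cite[Ch.~VI, \S 4]{se}), and $\End(JX) \otimes \QQ_\ell$ acts faithfully on the rational Tate module of $JX$.
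\end{rem}

\begin{rem}
Tameness cannot be dropped from Theorem 1, even for Galois coverings. Let $q$ be a power of an odd prime $p$, and let $X$ be the curve $y^2 = x^q - x$ over $\overline{\FF}_p$, of genus $g = (q-1)/2$. Let $G$ be the group of the automorphisms
$$
(x,y) \mapsto (\alpha^2 x + \beta, \; \alpha y), \qquad \alpha^2 \in \FF_q^*, \; \beta \in \FF_q.
$$
The quotient of $X$ by the translations is the $y$-line, and $G$ permutes the $q-1$ nontrivial characters of the translation group transitively. Hence each of these characters occurs exactly once in $H^1(X, \overline{\QQ}_\ell)$, and this representation of $G$ is irreducible. So the Hecke algebra of $X \ra X/G$ has dimension $4g^2$.
\end{rem}

\end{document}
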